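# Complex angular momentum analysis of conformal four-point functions: the leading Regge trajectory and the sharp bound on spinning gaps

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bros and Viano developed their harmonic analysis on the complex hyperboloid in order to derive Regge's interpolation in the spin from the principles of quantum field theory. We carry out this programme for the scalar four-point function of a unitary conformal theory in dimension $d\ge3$. Only positivity, crossing symmetry and discreteness of the spectrum are assumed.

We prove a Froissart–Gribov formula for all even spins $\ell\ge2$ and construct the leading Regge trajectory, a concave nondecreasing function of the spin. If the external field has dimension $\Delta$, the trajectory passes through the lowest operator of each even spin $\ell\ge2$ with $\ell>\Delta-d+1$. In this range we obtain Nachtmann's convexity property. We also obtain the conjecture of Caron-Huot, Mazáč, Rastelli and Simmons-Duffin that the generalized free field is the unique maximizer of the spin-$\ell$ gap. Explicit four-dimensional examples show that both statements can fail at every spin outside this range. The large-spin formula of the lightcone bootstrap is proved as an inequality for individual operators.

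## 1. INTRODUCTION AND DESCRIPTION OF THE RESULTS

The theorem F.G. of Bros and Viano [B,V] concerns invariant functions on a sphere which continue to a cut-domain with moderate growth. Their Fourier–Legendre coefficients are interpolated by the Laplace transform of the jump across the cut. The motivation was Regge's idea that the states of a field theory lie on trajectories parametrized by the spin. In the application to massive fields [B,V-2], the interpolation is obtained only above an undetermined degree of growth, and the existence of trajectories depends on further hypotheses on a Bethe–Salpeter kernel.

In a conformal theory the question can be answered without such hypotheses. Let $d\ge3$, $\alpha=(d-2)/2$, $\Delta\ge\alpha$, and put $k_h(z)=z^h\,{}_2F_1(h,h;2h;z)$. Let $g_{\tau,\ell}$ be the $d$-dimensional conformal block of twist $\tau$ (dimension minus spin) and spin $\ell$, normalized by $g_{\tau,\ell}\sim z^{\tau/2}k_{\tau/2+\ell}(\bar z)$ as $z\to0$. We consider functions $G$ on $]0,1[^2$ with the following properties.

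**(H1)** $G=1+\sum_{(\tau,\ell)\in\mathcal S}a_{\tau,\ell}\,g_{\tau,\ell}$, the series being convergent, with $a_{\tau,\ell}>0$.

**(H2)** In $\mathcal S$ the spins are even, $\tau\ge d-2$ if $\ell>0$, and $\tau>\alpha$ if $\ell=0$. Only finitely many elements have $\tau+\ell$ below any given bound.

**(H3)** $G(z,\bar z)=\Big[\dfrac{z\bar z}{(1-z)(1-\bar z)}\Big]^{\Delta}G(1-z,1-\bar z)$.

These are the usual bootstrap axioms for the four-point function of a Hermitian scalar primary of dimension $\Delta$. The generalized free field
$$G_0=1+(z\bar z)^\Delta+\Big[\frac{z\bar z}{(1-z)(1-\bar z)}\Big]^{\Delta}$$
satisfies them, with twists in $2\Delta+2\mathbb N$ [F,K]. We write $\tau_\ell$ for the least twist of spin $\ell$ in $\mathcal S$ ($+\infty$ if there is none), and $\tau_{\min}=\inf_\ell\tau_\ell$.

**Main Theorem.** *Let $G$ satisfy (H1)–(H3).*

*(I) The twists and coefficients of all spins $\ell\ge2$ are determined by a Froissart–Gribov transform of $G$, holomorphic in the half-plane $\operatorname{Re}J>1$.*

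*(II) There is a concave nondecreasing function $\tau(J)$, $J>1$, such that $\tau_\ell\ge\tau(\ell)$ for every even $\ell\ge2$. Equality holds whenever*
$$\ell>\Delta-d+1, \tag{1.1}$$
*and also whenever $\tau(\ell)<\tau(\infty):=\lim_{J\to\infty}\tau(J)$.*

*(III) One has $\tau(\infty)\le2\min(\Delta,\tau_{\min})$. If $\tau_\ell=2\Delta$ for a single even $\ell\ge2$ satisfying (1.1), then $G=G_0$.*

*(IV) For every twist $\tau$ occurring in $\mathcal S$,*
$$\liminf_{\ell\to\infty,\ \ell\text{ even}}\ell^{\tau}(2\Delta-\tau_\ell)\ \ge\ \gamma_\tau:=\frac{2\,\Gamma(\Delta)^2}{\Gamma(\Delta-\tau/2)^2}\sum_{\ell'}a_{\tau,\ell'}\frac{\Gamma(\tau+2\ell')}{\Gamma(\tau/2+\ell')^2}. \tag{1.2}$$

*(V) For $d=4$ and every integer $\Delta\ge5$, there is a solution with $\tau_\ell=2$ for the even spins satisfying (1.1), and $\tau_\ell=2\Delta$ for all the other even spins.*

In (1.2), $\gamma_\tau$ is understood to be $0$ when $\tau\in2\Delta+2\mathbb N$. Here are three consequences.

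a) The sequence $\tau_2,\tau_4,\dots$ is concave, nondecreasing and bounded by $2\Delta$ if $\Delta<d+1$. This covers every relevant or marginal field. The same holds for any $\Delta$ unless the sequence is eventually constant.

b) If the stress tensor occurs in $\mathcal S$, every even spin $\ell\ge2$ satisfying (1.1) carries an operator of twist at most $2(d-2)$.

c) If one conserved current of spin at least $4$ occurs, then a conserved current occurs at every even spin $\ell\ge2$ satisfying (1.1). Indeed, (II) gives $\tau(2)\ge d-2$, so concavity forces $\tau(J)=d-2$ for $J\ge2$.

Several of these statements have a long history in physics. The conformal Froissart–Gribov formula is due to Caron-Huot [C]. Convexity goes back to Nachtmann [N]. It was derived for conformal theories by Komargodski and Zhiboedov [K,Z], by Costa, Hansen and Penedones [C,H,P], and by Kundu [K]. The constant $\gamma_\tau$ was found in [F,K,P,S] and [K,Z], and the bound $2\tau_{\min}$ is expected from the additivity of twists discussed there and in [S]. The extremal property of $G_0$ was conjectured in [C,M,R,S, section 6] and has recently been tested numerically in [G,Z].

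These derivations were not given as mathematical proofs, and van Rees [R] lists the inversion formula and the properties of Regge trajectories among the claims still to be proved. The rigorous results known to us are those of Pal, Qiao and Rychkov [P,Q,R] and of van Rees [R]. They establish the accumulation of twists at $2\Delta$ and $2\Delta+2n$, with the asymptotic coefficients summed over spins. They make no assertion about a prescribed spin.

Our method has three steps.

The first follows the scheme of [B,V]. An Abel transformation turns $G$ into a periodic function on a cut-plane, to which one-dimensional Fourier–Laplace analysis applies (sections 2 and 3). The jump of this function turns out to be an Abel transform of Caron-Huot's double discontinuity.

The second uses the idea of [C,H,P] that convexity comes from the positivity of the double discontinuity. For $\Delta>1$, however, the latter is a distribution and not a positive measure at the light cone. Part (V) shows that this is a real obstruction. We overcome it by writing the transform of each crossed-channel term as a weighted sum of squares (proposition 2), and this produces the threshold (1.1).

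The third is a version of Landau's theorem on Dirichlet series (Appendix). It identifies the boundary of a domain of convergence with the position of an actual operator (section 4).

We do not claim that $\tau(J)$ is analytic. Outside the range (1.1), part (V) refutes the uniqueness assertion in the conjecture of [C,M,R,S], but we do not decide whether the inequality $\tau_\ell\le2\Delta$ itself persists there.

## 2. THE FOUR-POINT FUNCTION IN ITS CUT-DOMAIN

### 2.1 Two positive expansions

We use two known properties of the blocks in the range (H2). Put $u_k=(\alpha)_k/k!$.

**(B1)** (Expansion in Gegenbauer polynomials [H,R].) The block $g_{\tau,\ell}$ is a series with nonnegative coefficients in the *multiplets*
$$(z\bar z)^q\sum_{k=0}^Lu_ku_{L-k}\,z^{L-k}\bar z^k,\qquad q\in\tfrac\tau2+\mathbb N,\quad L\in\mathbb N,\quad 2q+L\ge\tau+\ell. \tag{2.1}$$

**(B2)** (Reduction to two dimensions [H]; see also [P,Q,R].) The block $g_{\tau,\ell}$ is a series with nonnegative coefficients in the products $k_h(z)k_{\bar h}(\bar z)$. Here $h,\bar h\in\frac\tau2+\mathbb N$, $h+\bar h\ge\tau+\ell$, and $\bar h-h$ is an even integer of modulus at most $\ell$.

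By (B1),
$$G=\sum b(r,q)\,z^r\bar z^q,\qquad b(r,q)=b(q,r)\ge0. \tag{2.2}$$
We have $b(0,0)=1$, and $r,q\ge\tau_{\min}/2>0$ in all other terms. Thus $G$ increases in each variable. Replace $z,\bar z$ by $\max(z,\frac12),\max(\bar z,\frac12)$ and apply (H3). This gives
$$G(z,\bar z)\le C\,(1-z)^{-\Delta}(1-\bar z)^{-\Delta}. \tag{2.3}$$

We introduce the variables $v,w$ by
$$z=\cosh^{-2}\tfrac v2,\qquad \bar z=\cosh^{-2}\tfrac w2,\qquad y(v)=\frac{1-z}z=\sinh^2\tfrac v2,$$
and we also write $G(v,w)$ for $G$ in these variables. One has
$$k_h(z)=4^he^{-hv}\,{}_2F_1(\tfrac12,h;h+\tfrac12;e^{-2v}).$$
Hence (B2) shows that $G$ is a series with nonnegative coefficients in powers of $e^{-v}$ and $e^{-w}$. Expanding only the first factor in (B2) gives
$$G=1+\sum_{j\in2\mathbb Z}\sum_h\mu_j(h)\,e^{-hv}\,k_{h+j}(\bar z),\qquad\mu_j(h)\ge0. \tag{2.4}$$

The block $(\tau,\ell)$ contributes to (2.4) only for $j\le\ell$. It contributes $4^{\tau/2}a_{\tau,\ell}$ to $\mu_\ell(\tau/2)$, and all its other contributions have $h\in\frac\tau2+1+\mathbb N$. So the $\mu_j$ with $j\ge2$ determine recursively all the $a_{\tau,\ell}$ with $\ell\ge2$. Each $\mu_j$ has discrete support. For $j\ge2$, the least element $h_j$ of this support satisfies
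$$\min\Big(\frac{\tau_j}2,\ 1+\inf_{\ell\ge j}\frac{\tau_\ell}2\Big)\le h_j\le\frac{\tau_j}2. \tag{2.5}$$

### 2.2 Analytic continuation and moderate growth

Let $\Omega=\{v:|\operatorname{Im}v|<\pi\}\setminus\,]-\infty,0]$. With principal powers, put
$$\psi_q(v)=(\sinh\tfrac v2)^{-2\Delta}(\tanh\tfrac v2)^{2q}.$$

**Lemma 1.** *The function $G$ extends holomorphically to $\Omega^2$. For $n=0,1$ the following bounds hold in this domain.*

*i) For $|\operatorname{Im}v|,|\operatorname{Im}w|\le\pi/2$,*
$$|\partial_w^nG|\le C(1+|v|^{-2\Delta})(1+|w|^{-2\Delta-n}). \tag{2.6}$$

*ii) For $|\operatorname{Im}v|,|\operatorname{Im}w|\le1$,*
$$G(v,w)=\sum b(r,q)\,\psi_r(v)\,\psi_q(w), \tag{2.7}$$
*and $\sum b(r,q)|\psi_r(v)\psi_q^{(n)}(w)|$ obeys the bound (2.6). If the term $r=q=0$ is omitted, $|w|^{-2\Delta-n}$ may be replaced by $|w|^{-\beta-n}$ for some $\beta\in\,]0,2\Delta[$.*

**Proof.** The substitution $z\to1-z$ replaces $e^{-v}$ by $\tanh^2(v/4)$. By (H3), $(y(v)y(w))^\Delta G$ is therefore a series with nonnegative coefficients in powers of $\tanh^2(v/4)$ and $\tanh^2(w/4)$.

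For $|\operatorname{Im}v|<\pi$ one has $|\tanh(v/4)|=\tanh(v_*/4)$, where $v_*\ge0$ is defined by
$$\frac1{z_*}:=\cosh^2\frac{v_*}2=\frac{\cosh^2(\operatorname{Re}v/2)}{\cos^2(\operatorname{Im}v/2)}\le\frac{1+|y(v)|}{\cos^2(\operatorname{Im}v/2)}. \tag{2.8}$$
The series thus converges on $\Omega^2$. By (2.3), the sum of the moduli of its terms is at most $C(z_*\bar z_*)^{-\Delta}$. This gives (2.6) for $n=0$, in any strip of half-width less than $\pi$.

Formula (2.7) is (H3) combined with (2.2). For $|\operatorname{Im}v|<\pi/2$ one has $|\tanh(v/2)|=\tanh(v_*/2)$, now with $y(v_*)=|y(v)|/\cos(\operatorname{Im}v)$. The same argument then gives the bound in ii) for $n=0$. When the identity term is omitted, a factor $|\tanh(w/2)|^{\tau_{\min}}$ can be extracted for small $w$.

Each term of these series continues across $]-\infty,0[$ with a single-valued modulus. Cauchy's inequality on discs of radius $c\min(1,|w|)$ therefore gives the case $n=1$. ∎

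## 3. THE ABEL TRANSFORMATION AND THE FROISSART–GRIBOV PROPERTY

### 3.1 The Abel transformation

For $f$ holomorphic in $\Omega$, with $f'$ bounded as $\operatorname{Re}w\to+\infty$, we put
$$\hat f(w)=-\frac{\sinh w}{\sqrt\pi}\int_0^\infty\frac{f'(w+s)\,ds}{\sqrt{\sinh(s/2)}\,\sqrt{\sinh(w+s/2)}},\qquad w\in\Omega. \tag{3.1}$$
The square roots are principal, and $\hat f$ is holomorphic in $\Omega$.

We have $y(w+s)-y(w)=\sinh(s/2)\sinh(w+s/2)$. So for $w>0$ the function $\hat f/\sinh w$ is the half-derivative of $f$ in the variable $y$, taken from infinity. This operation sends $y^{-a}$ to $\frac{\Gamma(a+1/2)}{\Gamma(a)}y^{-a-1/2}$. Apply it to $k_h=y^{-h}{}_2F_1(h,h;2h;-1/y)$, and use
$${}_2F_1(h,h+\tfrac12;2h;\xi)=(1-\xi)^{-1/2}\Big(\frac{1+\sqrt{1-\xi}}2\Big)^{1-2h}.$$
For $h>0$ this gives
$$\hat k_h(w)=\kappa(h)\,e^{-(h-1/2)w},\qquad\kappa(h)=\frac{4^h\,\Gamma(h+\frac12)}{\Gamma(h)}>0. \tag{3.2}$$

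**Lemma 2.** *Let $\beta>0$, $0<\delta\le1$, $\operatorname{Re}w\le1$ and $|\operatorname{Im}w|\le\pi/2$. Suppose that $w$ is at distance at least $\delta$ from $]-\infty,0]$, and that $|f'(w+s)|\le1+|w+s|^{-\beta-1}$ for $s\ge0$. Then*
$$|\hat f(w)|\le C_\beta\,\delta^{-\beta}(1+|w|)\,e^{|w|/2}.$$
*The same bound holds with absolute values under the integral sign.*

**Proof.** In the strip $|\operatorname{Im}\zeta|\le\pi/2$ one has $|\sinh\zeta|\asymp\min(1,|\zeta|)\,e^{|\operatorname{Re}\zeta|}$.

Where $|w+s|\le\min(1,|w|/2)$, the kernel of (3.1), including the factor $\sinh w$, is $O(e^{|w|/2})$. Moreover $\int_0^\infty|w+s|^{-\beta-1}ds=O(\delta^{-\beta})$.

Consider the remaining values of $s$. If $|w|\le1$, the substitution $s=|w|\sigma$ shows that they contribute $O(|w|^{-\beta})$. If $|w|\ge1$, then $f'$ is bounded there. For $s\le2|w|$ the kernel is $O(e^{|w|/2})$, apart from inverse square root singularities at $s=0$ and $s=-2\operatorname{Re}w$, and beyond that it decays exponentially. ∎

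### 3.2 Interpolation in the spin

Let $\hat G(v,w)$ be the transform of $G$ in its second variable. Let $\mathcal C_\delta$ be the polygonal contour with successive vertices $-\infty-i\delta$, $\delta-i\delta$, $\delta+i\delta$, $-\infty+i\delta$. For $T>0$ we put
$$\tilde F(J,T)=\frac1{i\pi}\int_{\mathcal C_\delta}e^{(J-1/2)w}\,\hat G(T-w,w)\,dw,\qquad0<\delta<\min(1,T). \tag{3.3}$$

**Proposition 1.** *The function $\tilde F(\cdot,T)$ is independent of $\delta$ and holomorphic for $\operatorname{Re}J>1$. It is of exponential type zero in each half-plane $\operatorname{Re}J\ge1+\varepsilon$. For every even $j\ge2$,*
$$\tilde F(j,T)=M_j(T):=\sum_h\kappa(h+j)\,\mu_j(h)\,e^{-hT}. \tag{3.4}$$

**Proof.** The first assertions follow from lemmas 1 and 2.

For real $v,w>0$, the transformation can be applied term by term to (2.4), because every $k_h$ decreases in $w$. The resulting series then converges absolutely for $\operatorname{Re}v,\operatorname{Re}w>0$. By (3.2),
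$$\Psi(w):=e^{-w/2}\,\hat G(T-w,w)=\sum_{j\in2\mathbb Z}M_j(T)\,e^{-jw},\qquad0<\operatorname{Re}w<T.$$
By analytic continuation, $\Psi(w+i\pi)=\Psi(w)$ whenever $\operatorname{Re}w<T$ and $-\pi<\operatorname{Im}w<0$.

We now argue as in proposition 1 of [B,V]. The number $i\pi M_j(T)$ is the integral of $e^{jw}\Psi$ from $\delta-i\pi/2$ to $\delta+i\pi/2$. We may add the two horizontal half-lines joining these points to $-\infty$, since their contributions cancel. As $\Psi=O((1+|w|)e^{|w|})$ away from the cut and $j>1$, the resulting contour can be deformed into $\mathcal C_\delta$. ∎

By Carlson's theorem, $\tilde F$ is the only interpolation of the $M_j$ with this growth.

### 3.3 The transforms of the crossed-channel terms

For $\operatorname{Re}h<\Delta$ and $\operatorname{Re}\lambda>1$ we define
$$K_r(h)=\int_1^\infty e^{hv}\psi_r(v)\,dv,\qquad W_q(\lambda)=\frac1{i\pi}\int_{\mathcal C_\delta}e^{(\lambda-1/2)w}\,\hat\psi_q(w)\,dw.$$

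Recall that $\psi_r=y^{-\Delta}(1+1/y)^{-r}$ and that $e^v\sim4y$ at infinity. Locally uniformly for real $h<\Delta$, we therefore have
$$K_r(h)\asymp(1+r)^{h-\Delta},\qquad K_r(h)\sim4^h\,\Gamma(\Delta-h)\,r^{h-\Delta}\quad(r\to\infty). \tag{3.5}$$
Also $|K_r(h)|\le K_r(\operatorname{Re}h)$.

We put $\omega(q)=1$ for $q\le\Delta-\frac12$, and $\omega(q)=\sin^2\pi(q-\Delta)$ for $q>\Delta-\frac12$. We denote by $Q$ the Legendre function of the second kind and by $\mathrm B$ the beta function.

**Proposition 2.** *Let $p=q-\Delta$.*

*i) For $p>-1$,*
$$W_q(\lambda)=\frac{8(2\lambda-1)}{\pi^{3/2}}\,\sin^2\!\pi p\int_0^1Q_{\lambda-1}\Big(\frac2z-1\Big)z^{\Delta-2}(1-z)^p\,dz. \tag{3.6}$$

*ii) For $q\ge0$, locally uniformly in $\operatorname{Re}\lambda>1$,*
$$|W_q(\lambda)|\le Ce^{|\operatorname{Im}\lambda|}\,\omega(q)\,(1+q)^{1-\Delta-\operatorname{Re}\lambda}.$$
*For real $\lambda$ and $q>\Delta-\frac12$, one has $W_q(\lambda)\asymp\omega(q)(1+q)^{1-\Delta-\lambda}$.*

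*iii) For all $q$, and for $\sigma=0$ or $\sigma=\alpha$,*
$$\sum_{k\ge0}\frac{(\sigma)_k}{k!}W_{q+k}(\lambda)=\frac{4(2\lambda-1)}{\pi^{3/2}}\sum_{n\ge0}\frac{(\lambda+1+\sigma-\Delta)_n}{n!}\Big[\sin\pi p\ \mathrm B(p+1+n,\lambda)\Big]^2. \tag{3.7}$$

**Proof.** i) The function $W_q$ is entire in $q$, so we may suppose $p>1$. Then $\psi_q'$ is bounded, and by dominated convergence $\mathcal C_\delta$ can be collapsed onto the negative axis.

Take $w=-a\pm i0$ in (3.1), and put $u=w+s$. The part $u>a$ of the integral is the same on both sides of the cut. For $|u|<a$ the denominator is $\pm i\sqrt{y(a)-y(u)}$. For $u<0$ one has $\psi_q(u\pm i0)=e^{\pm2\pi ip}\psi_q(-u)$. Hence
$$\hat\psi_q(-a-i0)-\hat\psi_q(-a+i0)=\frac{4i\sin^2\!\pi p}{\sqrt\pi}\,\sinh a\int_0^a\frac{\psi_q'(u)\,du}{\sqrt{y(a)-y(u)}}=\frac{8i\sin^2\!\pi p}{\sqrt\pi}\,R'(a),$$
where
$$R(a)=\int_0^a\frac{\psi_q(u)\,dy(u)}{\sqrt{y(a)-y(u)}}.$$
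Up to elementary factors, $R$ is the Radon–Abel transform $\mathcal R_3$ of [B,V].

Integrate by parts in $a$, and use
$$\int_u^\infty\frac{e^{-(\lambda-1/2)a}\,da}{\sqrt{y(a)-y(u)}}=2Q_{\lambda-1}(\cosh u). \tag{3.8}$$
Since $\psi_q=z^\Delta(1-z)^p$ and $|dy|=dz/z^2$, this gives (3.6).

ii) For $q\le\Delta-\frac12$ the bound follows from lemma 2. For larger $q$ we use (3.6). By (3.8), $|Q_{\lambda-1}|\le Q_{\operatorname{Re}\lambda-1}$. For real $\lambda$, the function $Q_{\lambda-1}(2/z-1)$ is positive, comparable to $z^\lambda$ near $0$, and logarithmic at $1$. Both assertions follow.

iii) For $p>1$, the summation over $k$ replaces $\Delta$ by $\Delta-\sigma$ in the power of $z$ in (3.6). In the integral
$$\int_0^1\!\!\int_0^1(t_1t_2)^p\,[(1-t_1)(1-t_2)]^{\lambda-1}\,(1-t_1t_2)^{\Delta-\sigma-1-\lambda}\,dt_1dt_2, \tag{3.9}$$
put $t_1t_2=1-z$ and $t_1=1-zs$. Euler's formula reads
$$2Q_{\lambda-1}(2/z-1)=z^\lambda\int_0^1[s(1-s)]^{\lambda-1}(1-zs)^{-\lambda}\,ds.$$
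It shows that (3.9) equals $2\int_0^1Q_{\lambda-1}(2/z-1)\,z^{\Delta-\sigma-2}(1-z)^p\,dz$. On the other hand, expanding the last factor of (3.9) in powers of $t_1t_2$ gives the series in (3.7).

Finally,
$$\sin\pi p\ \mathrm B(p+1+n,\lambda)=\frac{\pm\pi\,\Gamma(\lambda)}{\Gamma(-p-n)\,\Gamma(\lambda+p+1+n)} \tag{3.10}$$
is entire in $p$. The terms of index $n$ of both series in (3.7) are $O(n^{\sigma-\Delta-\operatorname{Re}\lambda})$, locally uniformly for complex $q$. Since $\sigma\le\Delta$, both sides are entire in $q$, and they agree everywhere. ∎

**Corollary.** *Let $\lambda>1$ be real.*

*a) If $\lambda>\Delta-1$, then for all $q\ge0$,*
$$W_q(\lambda)\ge\frac{4\sqrt\pi\,(2\lambda-1)\,\Gamma(\lambda)^2}{\Gamma(\Delta-q)^2\,\Gamma(\lambda+q-\Delta+1)^2}\ge0. \tag{3.11}$$

*b) If $\lambda>\Delta-\alpha-1$, then $V_q(\lambda):=\sum_ku_kW_{q+k}(\lambda)$ has a positive lower bound for $0\le q\le\Delta-\frac12$.*

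*c) One has $W_0(\lambda)=\dfrac{4\sqrt\pi\,(2\lambda-1)\,\Gamma(\lambda+\Delta-1)}{\Gamma(\Delta)^2\,\Gamma(\lambda-\Delta+1)}$.*

**Proof.** In cases a) and b) the Pochhammer symbols in (3.7) are positive. For a), keep the term $n=0$. For b), the quantity (3.10) is nonzero for large $n$ if $p\notin\mathbb Z$, and for $n=-p-1$ if $p$ is a negative integer; moreover $V_q$ is continuous in $q$. Part c) is Gauss's summation applied to (3.7). ∎

### 3.4 The inversion formula

For even $j\ge2$, we introduce
$$c_j(h)=\int_2^\infty e^{hT}M_j(T)\,dT=\sum_{h'}\kappa(h'+j)\,\mu_j(h')\,\frac{e^{2(h-h')}}{h'-h}. \tag{3.12}$$
The integral converges for $\operatorname{Re}h<h_j$. The sum is meromorphic in $\mathbb C$, with simple poles exactly on the support of $\mu_j$.

**Theorem 1.** *For even $j\ge2$ and $1-j<\operatorname{Re}h<0$,*
$$c_j(h)=E_j(h)+\sum b(r,q)\,K_r(h)\,W_q(h+j). \tag{3.13}$$
*The function $E_j$ is holomorphic for $\operatorname{Re}h>1-j$, and is $O(e^{|\operatorname{Im}h|})$ in closed vertical strips of this half-plane. Moreover $E_j(h)=O(j^{2\Delta-1})$ as $j\to\infty$, uniformly for $0\le h\le\Delta$.*

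**Proof.** Insert (3.3) into (3.12) and put $v=T-w$. The variable $v$ runs over the half-line $2-w+\mathbb R_+$. Since $\operatorname{Re}h<0$, we may replace it by the segment $[2-w,1]$ followed by $[1,\infty[$.

On $[1,\infty[$ we insert (2.7). By lemmas 1 ii) and 2, everything converges absolutely when $1-j<\operatorname{Re}h<0$. This gives the series in (3.13).

The segment gives
$$E_j(h)=\frac1{i\pi}\int_{\mathcal C_\delta}dw\;e^{(j-1/2)w}\int_{2-w}^1e^{h(v+w)}\,\hat G(v,w)\,dv.$$
On it, $\operatorname{Re}v\ge1$, $1+\operatorname{Re}w\le\operatorname{Re}(v+w)\le2$ and $|\operatorname{Im}(v+w)|\le\delta$. Lemmas 1 and 2 then give the holomorphy and the bound in strips. The last estimate follows by choosing $\delta=1/j$. ∎

Together with proposition 1, this proves part (I). The function $2\sin^2\!\pi p\;\psi_q$ is the double discontinuity of $\psi_q$. Formulas (3.6) and (3.13) are therefore an exact collinear form of the inversion formula of [C].

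## 4. THE LEADING REGGE TRAJECTORY

### 4.1 Construction of the trajectory

For real $h<\Delta$ and $J>1$, we define
$$Z(h,J)=\sum b(r,q)\,\omega(q)\,(1+r)^{h-\Delta}(1+q)^{1-\Delta-h-J},$$
$$\tau(J)=2\sup\{h<\Delta:\ Z(h,J)<\infty\}. \tag{4.1}$$

**Proposition 3.** *The function $\tau(J)$ is concave and nondecreasing, and $0\le\tau(J)\le2\Delta$. For even $j\ge2$ one has $h_j\ge\tau(j)/2$, and (3.13) holds for $1-j<\operatorname{Re}h<\tau(j)/2$.*

**Proof.** By (2.3), $\sum_{r\le R,\,q\le R'}b(r,q)\le C(RR')^\Delta$ for $R,R'\ge1$. A dyadic decomposition then shows that $Z(h,J)<\infty$ for $1-J<h<0$.

The set where $Z$ is finite is convex by Hölder's inequality, and $Z$ decreases in $J$. This proves the first assertions. It also shows that $Z(h,J)<\infty$ for $1-J<h<\tau(J)/2$.

By (3.5) and proposition 2 ii), the series in (3.13) is holomorphic for $1-j<\operatorname{Re}h<\tau(j)/2$. Hence $c_j$ has no pole there. ∎

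### 4.2 The trajectory passes through the lowest operators

**Theorem 2.** *Part (II) of the Main Theorem holds. In the cases of equality stated there, $h_\ell=\tau_\ell/2$.*

**Proof.** By (2.5) and proposition 3, $\tau_\ell\ge\tau(\ell)$ for all even $\ell\ge2$.

Fix an even $j\ge2$, and put $h^*=\tau(j)/2$. We shall show that $h_j=h^*$ under either of the conditions

(a) $\tau(j)<\tau(\infty)$;

(b) $h^*+j>\Delta-\alpha-1$.

Suppose first that $h^*=\Delta$. As $h$ increases to $\Delta$, all terms of the series (3.13) are nonnegative by (3.11), and the term $K_0(h)W_0(h+j)$ tends to infinity. So $c_j$ has a pole at $\Delta$, and $h_j=h^*$.

Now suppose that $h^*<\Delta$, and assume for a contradiction that $h_j>h^*$. Then the series in (3.13) continues holomorphically to a strip $|\operatorname{Re}h-h^*|<\eta$, where it is $O(e^{|\operatorname{Im}h|})$. We take $\eta<\frac14$ sufficiently small.

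We shall discard a part of the series for which the corresponding part of $Z$ converges throughout the strip. The rest will be written as $\sum_\xi m_\xi\Phi_\xi(h)e^{hX_\xi}$, with $\Phi_\xi$ as in lemma A of the Appendix, and with $\sum m_\xi e^{hX_\xi}$ comparable to the remaining part of $Z(h,j)$. Lemma A then gives $Z(h,j)<\infty$ for some $h>h^*$, which contradicts (4.1).

For a monomial with $q>\Delta-\frac12$ and coefficient $b$, we put
$$X=\log\frac{1+r}{1+q},\qquad m=b\,\omega(q)\,(1+r)^{-\Delta}(1+q)^{1-\Delta-j}. \tag{4.2}$$
By (3.5) and proposition 2 ii), the corresponding $\Phi$ is $O(e^{|\operatorname{Im}h|})$ and $\Phi(h^*)$ is bounded below by a positive constant, both uniformly. Monomials with $\omega(q)=0$ contribute nothing.

*Case (a).* The convergence of the part $q\le\Delta-\frac12$ of $Z(h,J)$ does not depend on $J$. This part therefore converges for all $h<\tau(\infty)/2$, and we discard it. All other terms are covered by (4.2).

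*Case (b).* We group the terms into the multiplets (2.1). Those with $q>\Delta-\frac12$ are treated monomial by monomial through (4.2). A multiplet with $q\le\Delta-\frac12$ contributes its coefficient times
$$\Xi_{q,L}(h)=\sum_{k=0}^Lu_ku_{L-k}\,K_{q+L-k}(h)\,W_{q+k}(h+j).$$

Let $x=\operatorname{Re}h>-\frac14$. Up to a factor $Ce^{|\operatorname{Im}h|}$, the $k$-th term is bounded by
$$(1+k)^{\alpha-\Delta-x-j}\,(1+L-k)^{\alpha-1+x-\Delta}.$$
We divide by $(1+L)^{\alpha-1+x-\Delta}$ and use $\alpha\le\Delta$. The terms with $k\le L/2$ are then dominated by the summable sequence $C(1+k)^{-x-j}$. The sum of the other terms is
$$O\big(L^{1-j-2x+\max(0,x)}\log L\big),$$
which tends to $0$.

We therefore take $X=\log(1+L)$, and $m$ equal to the coefficient of the multiplet times $(1+L)^{\alpha-1-\Delta}$. The estimate just made shows that $\Phi=O(e^{|\operatorname{Im}h|})$ uniformly. It also shows that the contribution of the multiplet to $Z$ is comparable to $me^{hX}$, the lower bound coming from $k=0$. By (3.5) and dominated convergence,
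$$\Phi(h^*)\longrightarrow\frac{4^{h^*}\,\Gamma(\Delta-h^*)}{\Gamma(\alpha)}\,V_q(h^*+j)\qquad(L\to\infty),$$
uniformly in $q$. By part b) of the corollary, this limit has a positive lower bound. Thus $\Phi(h^*)\ge c>0$ for $L>L_0$. We discard the finitely many multiplets with $L\le L_0$ and $q\le\Delta-\frac12$, and lemma A applies.

We have proved that $h_j=h^*$ in both cases. Since $\tau_\ell\ge\tau(\ell)\ge\tau(j)$ for all even $\ell\ge j$, formula (2.5) gives $\tau_j=2h_j=\tau(j)$.

It remains to treat (1.1). Condition (b) holds for all large $j$, so $\tau(\infty)\ge d-2$ by (H2). Let $j$ satisfy (1.1) but not (a). Then $h^*\ge\alpha$, and $h^*+j>\Delta-d+1+\alpha=\Delta-\alpha-1$, which is (b). ∎

### 4.3 Large spin, and the extremal property of the generalized free field

**Theorem 3.** *Inequality (1.2) holds.*

**Proof.** Put $A_j=8\sqrt\pi\,4^\Delta\,\Gamma(\Delta)^{-2}j^{2\Delta-1}$. We first show that, for fixed $T$,
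$$e^{\Delta T}M_j(T)/A_j\longrightarrow(1-e^{-T})^{-2\Delta}\qquad(j\to\infty). \tag{4.3}$$
Use (3.3) with $\delta=1/j$. By lemmas 1 ii) and 2, the terms of (2.7) other than the identity contribute $O(j^{\beta-1})$. Replacing $\psi_0(T-w)$ by $\psi_0(T)$ in the identity term costs $O(j^{2\Delta-2})$. What remains is $\psi_0(T)W_0(j)$, and part c) of the corollary gives (4.3).

Suppose now that $j^\tau(\Delta-h_j)$ tends to a finite limit $\theta\ge0$ along a sequence of even $j$. Fix $N>\theta$, and put $x=Nj^{-\tau}$ and $h=\Delta-x$. For large $j$ in the sequence, $h<h_j=\tau(j)/2$.

*Upper bound.* For $T'\ge T$ one has $M_j(T')\le M_j(T)\,e^{-h_j(T'-T)}$. Hence, for fixed $T>2$,
$$c_j(h)\le Te^{\Delta T}M_j(2)+\frac{e^{hT}M_j(T)}{h_j-h}.$$
Apply (4.3), and then let $T\to\infty$. We obtain
$$\limsup\,x\,c_j(h)/A_j\le\frac N{N-\theta}.$$

*Lower bound.* In (3.13), $xE_j(h)=o(A_j)$, and all terms of the series are nonnegative. We keep the identity, for which $K_0(h)\sim4^\Delta/x$. We also keep the terms with $q=\tau/2$ that come from a finite set of operators $(\tau,\ell')$.

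After summation over $r$, the terms of one such operator replace $\psi_r(v)$ by $a_{\tau,\ell'}\,y(v)^{-\Delta}k_{\tau/2+\ell'}(1-z)$. As $v\to\infty$,
$$k_{\tau/2+\ell'}(1-z)=\frac{\Gamma(\tau+2\ell')}{\Gamma(\tau/2+\ell')^2}\,v+O(1).$$
The integral against $e^{hv}$ is thus asymptotic to $4^\Delta x^{-2}\,a_{\tau,\ell'}\,\Gamma(\tau+2\ell')\,\Gamma(\tau/2+\ell')^{-2}$. Apply (3.11) with $q=0$ and with $q=\tau/2$, and then enlarge the finite set. We obtain
$$\liminf\,x\,c_j(h)/A_j\ge1+\frac{\gamma_\tau}{2N}.$$

Comparing the two bounds and letting $N\to\infty$ gives $2\theta\ge\gamma_\tau$. Since $\tau_j=2h_j$ for large $j$, this is (1.2). ∎

**Theorem 4.** *If $\tau_\ell=2\Delta$ for an even $\ell\ge2$ satisfying (1.1), then $G=G_0$.*

**Proof.** By theorem 2 and monotonicity, $\tau_j=2\Delta$ for all even $j\ge\ell$. By theorem 3, every $\gamma_\tau$ vanishes, so all twists belong to $2\Delta+2\mathbb N$.

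By (3.6), only the identity then contributes to the series (3.13). The same is true for $G_0$. The functions $c_j$ attached to $G$ and $G_0$ thus have the same polar parts, and the two solutions have the same $\mu_j$ for $j\ge2$. By §2.1 they have the same coefficients for all spins $\ge2$.

Suppose that $G\ne G_0$, and let $2\Delta+2n$ be the least dimension at which the scalar coefficients differ. Put $D=(z\bar z)^{-\Delta}(G-G_0)$. The coefficient of $z^n$ in $D$ is a nonzero multiple of $\bar z^{-\Delta}k_{\Delta+n}(\bar z)$, which is singular at $\bar z=1$.

The expansion in powers of $e^{-v}$ and $e^{-w}$ shows that $D$ is holomorphic on $(\mathbb C\setminus[1,\infty[)^2$. Since $D(z,\bar z)=D(1-z,1-\bar z)$, it is also holomorphic on $(\mathbb C\setminus\,]-\infty,0])^2$. For nonreal $\bar z$ it is therefore entire in $z$.

Let $D_k(\bar z)$ be its Taylor coefficients at $z=\frac12$. On $\mathbb C\setminus\,]-\infty,0]$ the functions $|D_k|^{1/k}$ are subharmonic and locally uniformly bounded, and they tend to $0$ almost everywhere. By the mean value inequality they tend to $0$ locally uniformly. Hence $D$ is holomorphic near $(z,\bar z)=(0,1)$, a contradiction. ∎

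### 4.4 The asymptote of the trajectory

The following theorem completes the proof of part (III). Its mechanism is that of Mandelstam's elastic unitarity equation: a double discontinuity is bounded below by the square of a simple one.

**Theorem 5.** *One has $\tau(\infty)\le2\tau_{\min}$.*

**Proof.** Suppose not. Choose $h$ and $J$ with $\tau_{\min}<h<\Delta$ and $Z(h,J)<\infty$. Since $\tau_\ell\ge\tau(\ell)$, the value $\tau_{\min}$ is attained, and only by finitely many operators.

Put $\bar z=1-\varepsilon$ with $0<\varepsilon<\frac12$. By (2.2) and (H3),
$$\Big(\frac\varepsilon{1-\varepsilon}\Big)^{\Delta}\sum b(r,q)\,z^{q-\Delta}(1-\varepsilon)^r=(1-z)^{-\Delta}\,G(1-z,\varepsilon). \tag{4.4}$$
This holds in the unit disc cut along $]-1,0]$. Fix $0<\varrho<1$ and an integer $N>2\Delta$. We apply to (4.4) the functional
$$\Lambda f=\int_{|z|=\varrho,\ |\arg z|<\pi}f(z)\,(z+\varrho)^N\,dz.$$

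*Left-hand side.* Direct integration gives $|\Lambda z^{q-\Delta}|\le C\varrho^q\,\omega(q)^{1/2}$. By (2.3),
$$\sum b(r,q)\,\varrho^q(1-\varepsilon)^r\le C\varepsilon^{-\Delta}.$$
Since $(1-\varepsilon)^r\le C[\varepsilon(1+r)]^{h-\Delta}$, we also have
$$\sum b(r,q)\,\omega(q)\,\varrho^q(1-\varepsilon)^r\le C\varepsilon^{h-\Delta}Z(h,J).$$
By the Cauchy–Schwarz inequality, the left-hand side of (4.4) gives $O(\varepsilon^{h/2})$.

*Right-hand side.* One has $\Lambda(1-z)^{-\Delta}=0$. For $0<z<1$, as $\varepsilon\to0$,
$$\varepsilon^{-\tau_{\min}/2}\big(G(1-z,\varepsilon)-1\big)\longrightarrow U(z)=\sum_\ell a_{\tau_{\min},\ell}\,k_{\tau_{\min}/2+\ell}(1-z).$$
For complex $z$, positivity and (2.3) bound the left member by $Cz_*^{-\Delta}$, with $z_*$ as in (2.8). By Vitali's theorem the convergence holds on $\mathbb C\setminus\,]-\infty,0]$. On the circle, (2.8) gives $z_*^{-\Delta}\le C|z+\varrho|^{-2\Delta}$, so we may pass to the limit under $\Lambda$.

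The sum defining $U$ is finite. Hence $U=-U_1\log z+U_2$, with $U_1,U_2$ holomorphic in the unit disc and $U_1(0)>0$. For small $\varrho$ it follows that
$$\big|\Lambda\big((1-z)^{-\Delta}U\big)\big|=2\pi\int_{-\varrho}^0(1-z)^{-\Delta}\,U_1(z)\,(z+\varrho)^N\,dz>0.$$
So the right-hand side of (4.4) gives a quantity of exact order $\varepsilon^{\tau_{\min}/2}$. This forces $h\le\tau_{\min}$, a contradiction. ∎

### 4.5 Complements: sharpness of the range of spins

We now prove part (V). Let $d=4$ and $\Delta=m+1$, with $m\ge4$ an integer. Write
$$y=\frac{1-z}z,\qquad\bar y=\frac{1-\bar z}{\bar z},\qquad f\wedge g=f(z)g(\bar z)-g(z)f(\bar z).$$
The four-dimensional blocks are [D,O]
$$g_{\tau,\ell}=\frac{k_{\tau/2-1}\wedge k_{\tau/2+\ell}}{y-\bar y}.$$
Put $e_1=1$, $e_2=y^{-m}$ and $e_3=(-z)^m$, and consider the rational function
$$G=G_0+c\,\frac{e_1\wedge e_2+e_2\wedge e_3+e_3\wedge e_1}{y-\bar y},\qquad0<c<\frac2m. \tag{4.5}$$
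It is modelled on Wick squares of free massless fields of helicity $(\Delta-2)/2$. Rational solutions of this kind were studied in [N,S,T].

**Proposition 4.** *The function (4.5) satisfies (H1)–(H3). Its spectrum is that of $G_0$, together with one operator of twist $2$ for each even spin $\ell\ge\Delta-2$.*

**Proof.** The map $f\mapsto y^{-m}f(1-z)$ exchanges $e_1$ and $e_2$ and fixes $e_3$. It therefore changes the sign of the numerator in (4.5). Crossing multiplies $(y-\bar y)^{-1}$ by $-y\bar y$. This proves (H3).

We use the standard expansion (see [S])
$$y^{-m}=\sum_{h\ge m}S_hk_h,\qquad S_h=\frac{\Gamma(h)^2\,\Gamma(h+m-1)}{\Gamma(m)^2\,\Gamma(2h-1)\,\Gamma(h-m+1)}>0.$$
The substitution $z\to z/(z-1)$ multiplies $k_h$ by $(-1)^h$, so $e_3=\sum(-1)^hS_hk_h$. The term $e_1\wedge(e_2-e_3)$ thus gives the blocks of twist $2$ and even spin $\ell\ge m-1$, with coefficients $2cS_{\ell+1}$.

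The coefficients of $y^{-m-1}$ are $S_h\,[h(h-1)-m(m-1)]/m^2$. Moreover,
$$(y-\bar y)(y\bar y)^{-\Delta}=y^{-m}\wedge y^{-m-1}.$$
The term $(z\bar z)^\Delta$ of $G_0$ doubles the even spins and cancels the odd ones. Adding the term $e_2\wedge e_3$, we find for $h\ge m$ and even $\ell$
$$a_{2h+2,\ell}=2S_hS_{h+\ell+1}\Big[\frac{(\ell+1)(2h+\ell)}{m^2}-(-1)^hc\Big].$$
These coefficients are positive because $c<2/m$. ∎

For this solution, $\tau_\ell=2$ when $\ell>\Delta-3$, and $\tau_\ell=2\Delta$ when $\ell\le\Delta-3$. At every even spin $\ell\ge2$ excluded by (1.1), both the monotonicity of $\tau_\ell$ and the conclusion of theorem 4 therefore fail. The example also shows that (1.2) cannot be replaced by an equality in general.

## APPENDIX

The following lemma is a variant of Landau's theorem that a Dirichlet series with positive coefficients is singular at its abscissa of convergence. The coefficients are now allowed to depend analytically on the variable.

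**Lemma A.** *Let $m_\xi\ge0$ and $X_\xi\in\mathbb R$ be countable families. Let the functions $\Phi_\xi$ be holomorphic in the strip $|\operatorname{Re}h-h^*|<\eta$, and suppose that, uniformly in $\xi$,*
$$|\Phi_\xi(h)|\le Ce^{|\operatorname{Im}h|},\qquad\Phi_\xi(h^*)\ge c>0.$$
*Assume that $\sum m_\xi e^{hX_\xi}<\infty$ for $h^*-\eta<h<h^*$. Assume also that $F(h)=\sum m_\xi\Phi_\xi(h)e^{hX_\xi}$ continues holomorphically to the whole strip, with $F=O(e^{|\operatorname{Im}h|})$.*

*Then $\sum m_\xi e^{hX_\xi}<\infty$ for some $h>h^*$.*

**Proof.** We may take $h^*=0$. For small $\varepsilon>0$, put
$$\mathcal L[\Phi](x)=\frac1{2\pi i}\int_{\operatorname{Re}h=\sigma}\Phi(h)\,e^{hx}\,\frac{\pi\,dh}{2\varepsilon\cos(\pi h/2\varepsilon)},\qquad|\sigma|<\varepsilon.$$
This does not depend on $\sigma$, and $\mathcal L[1](x)=1/(2\cosh\varepsilon x)$.

The function $\Phi_\xi(h)-\Phi_\xi(0)$ is $O(|h|e^{|\operatorname{Im}h|})$ for $|\operatorname{Re}h|\le\eta/2$. To estimate its transform, move the contour to $\operatorname{Re}h=-2\varepsilon$ if $x\ge0$, and to $\operatorname{Re}h=2\varepsilon$ if $x<0$. One pole is crossed. Both the residue and the new integral are $O(\varepsilon e^{-\varepsilon|x|})$, uniformly in $\xi$. We can therefore fix $\varepsilon$ so that
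$$\operatorname{Re}\mathcal L[\Phi_\xi](x)\ge c'e^{-\varepsilon|x|}\qquad\text{for all }\xi\text{ and }x,$$
with $c'>0$.

On the line $\sigma=-\varepsilon/2$ we may sum under the integral sign. This gives
$$\sum m_\xi\,\mathcal L[\Phi_\xi](X_\xi-M)=\mathcal L[F](-M).$$
Taking $\sigma=\varepsilon/2$ shows that the right-hand side is $O(e^{-\varepsilon M/2})$. Hence
$$\sum_{|X_\xi-M|\le1}m_\xi\le Ce^{-\varepsilon M/2}.$$
The part $X_\xi\ge0$ of the series $\sum m_\xi e^{hX_\xi}$ thus converges for $h<\varepsilon/2$. The part $X_\xi<0$ converges for all $h\ge0$ by hypothesis. ∎
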